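\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\PP{\mathbf{P}}
\def\AA{\mathbf{A}}
\def\CC{\mathbb{C}}
\def\OO{\mathcal{O}}
\def\F{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cC{\mathcal{C}}
\def\cX{\mathcal{X}}
\def\cM{\mathcal{M}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\sbar{\overline{\mathcal{S}}}
\def\Cr{\mathrm{Cr}}
\def\Sing{\mathrm{Sing}}

\begin{document}
\title[Theta-characteristics in almost linear codimension]{A Petri theorem for theta-characteristics in almost linear codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This paper studies the stratification of the moduli space $\cS_g$ of smooth complex spin curves $[C,\eta]$ by the number of sections of $\eta$. The closed strata are the \emph{spin Brill-Noether loci}
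$$\cS_g^r:=\{[C,\eta]\in \cS_g: h^0(C,\eta)\geq r+1,\ \ h^0(C,\eta)\equiv r+1 \bmod 2\}.$$
The first of them is the theta-null divisor $\cS_g^1$. Its class is used in \cite{F2} to show that the even spin moduli space is of general type for $g>8$, and it is the prototype of the spin Brill-Noether divisors of \cite{F3}. For the deeper strata, Harris \cite{H} proved that every component of $\cS_g^r$ has codimension at most $\binom{r+1}{2}$. Nagaraj \cite{N} showed that their infinitesimal structure is governed by the \emph{Gaussian map}
$$\psi=\psi_\eta:\wedge^2H^0(C,\eta)\rightarrow H^0(C,K_C^{\otimes 2}),\qquad s\wedge s'\mapsto s\,ds'-s'\,ds,$$
which plays the part of the Petri map. Where $\psi_\eta$ is injective, the stratification is locally that of skew-symmetric matrices by rank, up to a smooth factor.

To what extent is this expected picture the true one? The question is raised in \cite{F1}. Teixidor i Bigas determined the dimension of $\cS_g^r$ for $r\leq 4$ in \cite{T1}, and proved in \cite{T2} that the curves with a vanishing theta-null form an irreducible divisor. For larger $r$, a component of the expected codimension was constructed by Farkas \cite{F1} for $r\leq 11$, $r\neq 10$, and by Benzo \cite{B1}, \cite{B2} whenever $g\geq \lfloor (r^2+10r+1)/4\rfloor$; see also \cite{HT}. These constructions give no information about other components. Our main result applies to all theta-characteristics at once, whatever their number of sections:

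\begin{theorem}\label{petri}
Let $Z\subset \cS_g$ be an irreducible subvariety of codimension $c$. If at a general point of $Z$ the kernel of $\psi_\eta$ contains a non-zero tensor of rank at most $2k$, then
$$g\leq 6c\,\lceil \log_2(2k)\rceil.$$
In particular, outside a closed subset of $\cM_g$ of codimension at least $g/(6\log_2 g)$, every theta-characteristic has injective Gaussian map.
\end{theorem}

It follows that, for all $g$ and $r$, every component of $\cS_g^r$ has codimension at least
$$\min\Bigl\{\binom{r+1}{2},\ \frac{g}{6\log_2 g}\Bigr\}.$$
We also obtain the analogues for theta-characteristics of the dimension and irreducibility theorems of classical Brill-Noether theory:

\begin{theorem}\label{bn}
Fix $r\geq 2$ and $g\geq 7(r+1)^2\lceil\log_2(r+2)\rceil$. Then $\cS_g^r$ is irreducible, normal and Cohen-Macaulay, of codimension $\binom{r+1}{2}$ in $\cS_g$. At its general point $h^0(C,\eta)=r+1$ and $\psi_\eta$ is injective.
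\end{theorem}

Both theorems have the right order of magnitude up to the logarithmic factor. The hyperelliptic locus has codimension $g-2$. For $g\geq 7$, a hyperelliptic curve carries a theta-characteristic with four sections, whose Gaussian map factors through the $5$-dimensional space $H^0(\PP^1,\OO(4))$ and so is not injective. For $2r+1\leq g\leq \binom{r+1}{2}+1$, hyperelliptic curves force $\cS_g^r$ to have a component of excess dimension. We do not know whether the logarithm can be removed, and we have not optimized the constants.

The difficulty in treating an arbitrary component is that one cannot choose how it degenerates. Our first step is a statement about all subvarieties of $\cM_g$:

\begin{theorem}\label{limit}
Let $Z\subset\cM_g$ be an irreducible subvariety of codimension $c$. Then curves in $Z$ degenerate, in a flat family, to an integral rational curve having at least $g-2c$ nodes.
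\end{theorem}

The other singularities of this curve may be arbitrary. The proof, in Section 2, lets the branch points of a function with a single pole collide, an idea going back to Arbarello \cite{A} and Diaz \cite{D}. We apply it at one singular point of minimal local degree, which keeps track of the number of moduli.

Theorem \ref{petri} is proved in Section 3. Near a suitable limit curve, each node imposes a condition on the tensors in the kernel of the Gaussian map. A single dimension count based on this loses a factor $k$. We close the nodes instead in groups of $3c$. Each group makes the space of sections so large that the kernel must contain a tensor of half the previous rank. That linear spaces of small codimension contain tensors of low rank is the principle behind Hopf's lemma and \cite{E}. The process ends with a tensor of rank $2$, which is impossible. In Section 4 we prove Theorem \ref{bn}, reversing the induction on the genus used in \cite{F1}.

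\section{Preliminaries on degenerating spin curves}

Throughout, $g\geq 2$. Local statements about $\cS_g$ and Cornalba's compactification $\sbar_g$ are read on universal deformation spaces, which are smooth \cite{C}.

\subsection{Neveu-Schwarz nodes}
On an annulus with coordinate $z$ in a smooth spin curve, $\eta$ is generated either by $\sqrt{dz}$ or by $\sqrt{dz/z}$. In the first case we say that the core of the annulus is \emph{Neveu-Schwarz}, or NS. On a compact subsurface, the number of boundary curves which are not NS is even. Indeed, after capping off the boundary, $\eta$ extends to a square root of the canonical bundle twisted by one point for each such curve. In particular:
\begin{equation}\label{pants}
\mbox{at least one boundary curve of a pair of pants is NS.}
\end{equation}

A node in a degeneration of spin curves is NS if its vanishing cycle is. The local model is the \emph{standard neck}
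$$(z-p)(w-q)=-t^2,\qquad |z|,|w|<2,$$
where $t,p,q$ are small parameters. It carries the sheaf generated by $\sqrt{dz}$ and $\sqrt{dw}$, with relations $(z-p)\sqrt{dw}=t\sqrt{dz}$ and $(w-q)\sqrt{dz}=-t\sqrt{dw}$. This sheaf is flat over the parameters. A section is uniquely of the form $\alpha(z)\sqrt{dz}+\beta(w)\sqrt{dw}$, with $\alpha,\beta$ holomorphic on the two discs. On the circles $|z|=1$ and $|w|=1$ it reads respectively
\begin{equation}\label{neck}
\Bigl(\alpha(z)+\frac{t\,\beta(w)}{z-p}\Bigr)\sqrt{dz}\qquad\mbox{and}\qquad \Bigl(\beta(w)-\frac{t\,\alpha(z)}{w-q}\Bigr)\sqrt{dw}.
\end{equation}
For $t=0$ there is no gluing condition, and the sheaf is a direct image from the normalization.

NS nodes are those at which an exceptional component is inserted in \cite{C}. We call a stable spin curve with only NS nodes an \emph{NS curve}. It amounts to a smooth, possibly disconnected, spin curve together with pairs of points to be identified. Its universal deformation is obtained by deforming the pointed normalization and inserting standard necks. The irreducible NS curves with one node form a dense open subset $B_0^\circ$ of a boundary divisor of $\sbar_g$.

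\subsection{The skew-symmetric matrix}
We recall a construction of Mumford \cite{M} and Harris \cite{H}, in a form which allows singular curves. Let $\{X_x\}_{x\in P}$ be a flat proper analytic family of reduced curves over a polydisc $P$. Let $\F$ be a flat coherent sheaf whose fibres $\F_x$ are torsion-free of rank one with $\chi(\F_x)=0$. Suppose given a symmetric product $\F\otimes\F\rightarrow\omega$ to the relative dualizing sheaf, which is an isomorphism on the smooth locus. We set $H(x):=H^0(X_x,\F_x)$ and $M:=\dim H(0)$, and shrink $P$ whenever needed.

Choose $M$ smooth points of $X_0$ at which evaluation is bijective on $H(0)$. Extend them to sections with sum $D$, and choose fibre coordinates $\zeta_j$ along these. A section $s$ of $\F_x(D)$ has expansions $(a_j/\zeta_j+b_j+\cdots)\sqrt{d\zeta_j}$, which define vectors $a,b\in\CC^M$. For two such sections, the residue theorem gives
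$$a\cdot b'+a'\cdot b=0.$$
Taking $x=0$ and $s'\in H(0)$, we find $a=0$. Thus $h^0(\F_0(D))=M$ and $H^1(\F_0(D))=0$. Consequently $s\mapsto b$ is an isomorphism $H^0(\F_x(D))\cong \CC^M$ for all $x$. The relation $a=A(x)b$ defines a holomorphic skew-symmetric matrix with
$$A(0)=0\qquad \mbox{and}\qquad \mathrm{Ker}\,A(x)=H(x).$$
For a tangent vector $v$ to $P$ we set $\partial_vA(b\wedge b'):=((\partial_vA)b)\cdot b'$, and extend linearly to $\wedge^2\CC^M$. For $F\in\wedge^2H(x)$, the quadratic differential $\psi(F)$ is defined on the smooth locus of $X_x$. We also view $F$ as a function of two points, via $(s\wedge s')(p,q)=s(p)s'(q)-s'(p)s(q)$.

\begin{lemma}\label{deriv}
Let $F\in\wedge^2H(x)$.
\begin{enumerate}
\item[(i)] Suppose that $v$ reglues a disc in the smooth locus of $X_x$, disjoint from $D$, by a vector field $\xi$ along its boundary. Then $\partial_vA(F)=\pm\frac{1}{4\pi i}\oint \xi\,\psi(F)$.
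\item[(ii)] Suppose that the family contains a standard neck, disjoint from $D$, and that the rest of the family does not depend on its parameters $t,p,q$. At a point where $t=0$, one has $\partial_tA(F)=\pm F(p,q)$.
\item[(iii)] If $x$ is a general point of an irreducible analytic subset $W\subset P$, then $\partial_vA(F)=0$ for all $v\in T_xW$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $F=s\wedge s'$. Extend $s$ to nearby fibres as the section of $\F(D)$ with the same vector $b$. In (i) and (ii), let $\Omega$ be the complement of the disc or of the neck. There the derivative $\dot s$ is a section of $\F_x(D)$ with polar coefficients $(\partial_vA)b$. By the residue theorem,
$$\partial_vA(F)=\frac{1}{2\pi i}\oint_{\partial\Omega}\dot s\,s'.$$
In case (i), along $\partial\Omega$ we have $\dot s=\pm(\xi s_z+\frac12\xi_zs)$, up to a section which is holomorphic on the disc and does not contribute. Integration by parts gives the formula. In case (ii), by (\ref{neck}), the section $\dot s$ equals $s(q)/(z-p)$ and $-s(p)/(w-q)$ on the two circles, again up to holomorphic terms. The formula follows from Cauchy's theorem.

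For (iii), note that $\mathrm{Ker}\,A$ is a vector bundle on $W$ near $x$. It suffices to differentiate $(Ab)\cdot b'=0$ for two local sections $b,b'$ of this bundle.
\end{proof}

Apply this to the universal deformation of a smooth spin curve. The locus $\cS_g^r$ is the preimage under $A$ of the variety of skew-symmetric matrices of corank at least $r+1$, where $M\equiv r+1\bmod 2$. This Pfaffian variety is normal and Cohen-Macaulay of codimension $\binom{r+1}{2}$, see \cite{KL}, and we give $\cS_g^r$ the induced scheme structure. Part (i) recovers Nagaraj's theorem that $dA(0)$ is, up to a constant, the transpose of $\psi_\eta$. Part (iii) shows that
\begin{equation}\label{rank}
\mathrm{rk}\,\psi_\eta\leq \mathrm{codim}(Z,\cS_g)
\end{equation}
at a general point of any irreducible subvariety $Z\subset \cS_g$.

\section{Rational limits of subvarieties of $\cM_g$}

We fix an irreducible subvariety $Z\subset\cM_g$ of codimension $c$. An integral projective curve is a \emph{limit of $Z$} if it is a fibre of a flat projective family over a smooth curve, whose general fibre is smooth with moduli in $Z$.

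Let $\cH$ be the open subset of the Hilbert scheme of $\PP^{g+1}$ consisting of integral curves of arithmetic genus $g$, embedded by a complete linear series of degree $2g+1$. On such a curve every line bundle of that degree is very ample and non-special, so it extends with its sections to any deformation. Therefore the limits of $Z$ are the curves parametrized by the closure $\cH_Z\subset \cH$ of the locus of smooth curves with moduli in $Z$. In particular, an integral flat specialization of limits is again a limit.

To a limit $X$ we associate its normalization, marked by the points $x_1,\ldots,x_m$ lying over $\Sing(X)$. The pointed curves of genus $h$ obtained in this way form a constructible set $N_{h,m}\subset\cM_{h,m}$. Dimensions are taken in the sense of stacks, so that $\dim\cM_{0,m}=m-3$ for every $m$.

\begin{lemma}\label{lift}
Let $R$ be the local ring of a smooth curve, with fraction field $K$. Let $\cC\rightarrow\mathrm{Spec}\,R$ be a flat projective family of integral curves, whose generic fibre is smooth and is the normalization of a curve $X_K$. Assume that the points over $\Sing(X_K)$ are given by sections $x_1,\ldots,x_m$, and that $p$ is a section in the smooth locus, disjoint from them. Then $X_K$ has an integral flat limit $X_0$ with a birational morphism $C_0\rightarrow X_0$, under which the preimage of $\Sing(X_0)$ is $\Sing(C_0)\cup\{x_1(0),\ldots,x_m(0)\}$.
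\end{lemma}

\begin{proof}
Write $\cC-p=\mathrm{Spec}\,S$ and set $S':=S\cap H^0(X_K-p,\OO)$. Then $S/S'$ is torsion-free over $R$. If $I$ is the ideal of the union of the sections $x_i$, then $I^N\subset S'$ for large $N$, so $S/S'$ is a finite free $R$-module. Hence $S'$ is a flat $R$-algebra of finite type. Its reduction embeds in that of $S$, with cokernel supported at the points $x_i(0)$. Adding back $p$ gives the required family. The images of the $x_i(0)$ are singular, since they are limits of singular points.
\end{proof}

The next result says that the geometric genus can be lowered at the cost of one modulus for each unit.

\begin{proposition}\label{step}
If $h\geq 1$ and $N_{h,m}\neq\emptyset$, there exist $h'<h$ and $m'$ with $N_{h',m'}\neq\emptyset$ and
$$\dim N_{h',m'}\geq \dim N_{h,m}-(h-h').$$
\end{proposition}

\begin{proof}
Choose a smooth irreducible variety $W$ of dimension $\dim N_{h,m}$, carrying a family of limits $X_w$ with simultaneous normalization $(C_w,x_1,\ldots,x_m)$, such that $W\rightarrow\cM_{h,m}$ is quasi-finite. Set $d:=3h+4$ and $b:=2h+d-1$.

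\emph{Step 1: a space of covers.} Let $T_0$ be the variety of triples $(w,p,f)$, where $p\in C_w-\{x_1,\ldots,x_m\}$ and $f\in H^0(C_w,\OO(dp))$ has a pole of order $d$ and $b$ distinct finite critical values. Since $d\geq 2h+4$, a general $f$ has these properties, for each $(w,p)$. Let $T$ be a component of the finite \'etale cover of $T_0$ given by the orderings $a_1,\ldots,a_b$ of the critical values. Then
$$\dim T=\dim W+d+2-h.$$
By Riemann's existence theorem, the map
$$\mathrm{br}:=(a_1,\ldots,a_b,f(x_1),\ldots,f(x_m)):T\rightarrow\AA^{b+m}$$
is quasi-finite. Let $Y$ be the normalization of the closure of its image in the function field of $T$. Then $T$ is open in $Y$, and $\mathrm{br}$ extends to a finite map on $Y$. Rescaling $f$ shows that $0\in\mathrm{br}(Y)$.

By an \emph{arc} we mean a map $\mathrm{Spec}\,R\rightarrow Y$ sending the generic point into $T$. Given an arc, let $\cC$ be the normalization of $\PP^1_R$ in the generic cover. After a base change, the central fibre $C_0$ is reduced. The finite critical values stay away from $\infty$, so $C_0$ has a single point over $\infty$, and this point is smooth. Thus $C_0$ is integral, and Lemma \ref{lift} produces a limit of $Z$ with the same normalization as $C_0$.

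\emph{Step 2: singular pieces.} Given $y\in Y$, choose small disjoint discs around the distinct values among the $a_j(y)$. Since $Y$ is normal, $y$ has a neighbourhood $U$ on which each $a_j$ stays in its disc, and such that $U\cap T$ is connected. For a cover in $U\cap T$, we call a connected component $\Sigma$ of the preimage of one of the discs a \emph{piece}. We denote by $e(\Sigma)$ its degree and by $I(\Sigma)\subset\{1,\ldots,b\}$ the set of critical points it contains. The collection of pairs $(e(\Sigma),I(\Sigma))$ is locally constant on $U\cap T$, hence depends only on $y$.

For any arc centred at $y$, the pieces are the Milnor fibres of the points of $C_0$ over these values, and $e(\Sigma)$ is the local degree of $f$ at the point. A point with $\beta$ branches and delta invariant $\delta\geq\beta-1$ has connected Milnor fibre, with first Betti number $2\delta-\beta+1$, see \cite{BG}. Since $\chi(\Sigma)=e(\Sigma)-|I(\Sigma)|$, the point is singular if and only if
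$$|I(\Sigma)|\geq e(\Sigma).$$
In that case we call the piece \emph{singular}. Singular pieces exist over $0\in\AA^{b+m}$, because $h\geq 1$. Let $e$ be the smallest degree of a singular piece, over all points of $Y$.

We claim that $e\leq h+1$. Take an arc for which $C_0$ has a singular point $\xi$, and a general function $\varphi\in H^0(C_0,\OO(dp))$. As $\OO(dp)$ is very ample, the local degree of $\varphi$ at $\xi$ is the multiplicity of $\xi$, which is at most $\delta_\xi+1\leq h+1$. As $\OO(dp)$ is non-special, $\varphi$ extends to $\cC$, and a general extension belongs to $T_0$ on the generic fibre. After a base change it defines a new arc with the same central fibre $C_0$. This proves the claim.

\emph{Step 3: counting moduli.} Pick $y\in Y$ with a singular piece $\Sigma$ of degree $e$, and pick $e$ indices in $I(\Sigma)$. Let $Y'\subset U$ be the locus where the corresponding $e$ critical values coincide. It contains $y$ and is cut out by $e-1$ equations, so
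\begin{equation}\label{lower}
\dim Y'\geq \dim W+d+3-h-e.
\end{equation}
Let $y'\in Y'$. The pieces of $y'$ which lie in $\Sigma$ over the common value have total degree $e$, and contain at least $e$ critical points. One of them is therefore singular. By minimality it has degree exactly $e$.

Take an arc centred at $y'$, and let $(C',B')\in N_{h',m'}$ be the pointed normalization of the resulting limit of $Z$. Then $h'<h$. The limit function $f'\in H^0(C',\OO(dp))$ is constant on an effective divisor $E$ of degree $e$ supported on $B'$. Since $d-e\geq 2h+3$, the divisor $dp-E$ is non-special. For given $(C',B',p)$, the functions with this property thus form finitely many vector spaces of dimension $d+2-e-h'$.

Each coordinate of $\mathrm{br}(y')$ is a critical value of $f'$ or a value of $f'$ on $B'$. Hence $(C',B',p,f')$ determines $y'$ up to finitely many choices. Only finitely many pairs $(h',m')$ occur, so for one of them
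$$\dim Y'\leq \dim N_{h',m'}+1+(d+2-e-h').$$
Comparison with (\ref{lower}) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
Starting from $\dim N_{g,0}=3g-3-c$, we apply Proposition \ref{step} until the genus is zero. We obtain $\dim N_{0,m}\geq 2g-3-c$ for some $m$. In particular $c_1:=2g-m\leq c$.

Let $X$ be a rational limit with $m$ points over its singular locus. If a singular point $\xi$ has $\beta_\xi$ branches, then $\sum_\xi\delta_\xi=g$ and $\sum_\xi(2\delta_\xi-\beta_\xi)=c_1$. A node contributes $0$ to the second sum. Any other singular point contributes at least $\max\{1,\delta_\xi-1\}\geq\delta_\xi/2$. Therefore $X$ has at least $g-2c_1\geq g-2c$ nodes.
\end{proof}

For spin curves we need the nodes to be NS. We arrange this by passing through triple points.

\begin{proposition}\label{nsnodes}
Let $Z\subset\cS_g$ be irreducible of codimension $c$, and let $Z^\circ\subset Z$ be a dense open subset. There is a flat projective family $\cX\rightarrow\Delta$ over a smooth pointed curve, whose general fibres are spin curves in $Z^\circ$, and whose central fibre is integral with at least $\frac{g-1}{2}-3c$ NS nodes.
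\end{proposition}

\begin{proof}
We apply the previous discussion to the image of $Z$ in $\cM_g$, and keep the notation $m$, $c_1$ and $\cH_Z$.

\emph{Step 1: triple points.} The configurations in $\AA^m$ which represent points of $N_{0,m}$ form a set of dimension at least $2g-c$, invariant under scaling. Its closure has a component $V$, a cone of codimension $c_2\leq c-c_1$. A dense subset of $V$ comes from an irreducible family of limits, with a fixed pattern of at least $g-2c_1$ nodes. Group these nodes into $\ell_0\geq \frac{g-1}{2}-c_1$ disjoint pairs. For each pair, equate the coordinate of one branch of the first node with that of one branch of the second. This defines a linear subspace $\Lambda\cong\AA^{m-\ell_0}$.

The intersection $V\cap\Lambda$ contains $0$, and its components have codimension at most $c_2$ in $\Lambda$. At a general point of a component, the $m-\ell_0$ coordinates of $\Lambda$ take at least $m-\ell_0-c_2$ distinct values. So at most $2c_2$ of them coincide with another one. Specialize the limits to this point by Lemma \ref{lift}. For all but at most $2c_2$ pairs, the two gluing conditions tend to two independent conditions which identify three distinct points, disjoint from all other branches. We obtain a limit $X$ with
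$$\ell\geq \ell_0-2c_2\geq \tfrac{g-1}{2}-2c$$
singular points isomorphic to the union of the coordinate axes in $\CC^3$.

\emph{Step 2: partial smoothing.} The semiuniversal deformation of such a triple point has base $\CC^3$ and equations
$$(j-i)X_iX_j=t_iX_j-t_jX_i,\qquad 1\leq i<j\leq 3.$$
The fibre is smooth exactly when $t_1t_2t_3\neq 0$. It is then the pair of pants parametrized by $X_j=t_j/(\zeta-j)$. If $t_j$ is the only vanishing coordinate, the fibre has one node, whose vanishing cycle is parallel to the $j$-th boundary curve.

The germ of $\cH$ at $[X]$ is smooth over the product of the deformation spaces of the singular points of $X$. Hence the closure of the locus of smooth curves is locally a product $B\times\CC^{3\ell}$ of pure dimension, with coordinates $t_{i1},t_{i2},t_{i3}$ for the $i$-th triple point. In this product $\cH_Z$ has codimension $c$.

Consider the variety of smooth curves in $\cH_Z$ together with a theta-characteristic giving a point of $Z$. Choose a component dominating $\cH_Z$, and let $\widetilde{\cH}$ be the normalization of $\cH_Z$ in its function field. Take a point of $\widetilde{\cH}$ over $[X]$. By normality, the spin curves in a small neighbourhood of this point form a connected family. So each of the $3\ell$ boundary curves is either NS throughout or nowhere. By (\ref{pants}), we may label the axes so that the first boundary curve of each triple point is NS.

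A component of $\{t_{11}=\cdots=t_{\ell 1}=0\}\subset\widetilde{\cH}$ through our point has image of codimension at most $c+\ell$ in $B\times \CC^{3\ell}$. At its general point, at most $c$ of the other coordinates $t_{ij}$ vanish. The corresponding curve has at least $\ell-c$ NS nodes. It remains to choose a curve in $\widetilde{\cH}$ through that point, whose general point lies over $Z^\circ$.
\end{proof}

\section{Gaussian maps near a curve with many nodes}

\subsection{A family of spin curves}
Let $\cX\rightarrow\Delta$ be a family as in Proposition \ref{nsnodes}, with local parameter $u$, and with $n$ NS nodes on the integral central fibre $X_0$. After a base change, $\eta$ is defined on the generic fibre. The surface $\cX$ is normal and $X_0$ is an integral principal divisor. Hence $\eta$ extends to a square root of $\omega$ on $\cX-\Sing(X_0)$. Let $\F$ be the direct image of this extension on $\cX$. It is reflexive, so it is flat over $\Delta$ with torsion-free fibres, and the product extends to $\F\otimes\F\rightarrow\omega$.

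After a further base change, the family has equation $z_iw_i=-\tau_i(u)^2$ near the $i$-th NS node. There $\F$ is the sheaf of the standard neck. Indeed, both sheaves are reflexive. Off the node they are square roots of $\omega$, so they differ by a character of the local fundamental group. This group is generated by the vanishing cycle, which is NS for both.

We enlarge the family in two ways. First, we replace the $i$-th neck by a standard neck with independent parameters $(t_i,p_i,q_i)$. Second, we choose finitely many smooth points of $X_0$ outside the necks, such that no non-zero element of $\psi(\wedge^2H^0(X_0,\F_0))$ vanishes at all of them. Around the $j$-th point we reglue a small coordinate disc by the Schiffer variation $\zeta\mapsto\zeta+y_j/\zeta$.

The result is a family as in Section 1.2, over a polydisc $P$ with coordinates $u,y_j,t_i,p_i,q_i$. We take $D$ outside the necks and the discs, and obtain the matrix $A$. The original family is the restriction to the curve $\Gamma\subset P$ on which $t_i=\tau_i(u)$ and $y_j=p_i=q_i=0$. Over the open set $P^\circ:=\{u\,t_1\cdots t_n\neq 0\}$ the fibres are smooth spin curves.

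All fibres are integral, so restriction of $H(x)$ to any disc is injective. This has two consequences.
\begin{enumerate}
\item[(a)] If $t_i=0$, then $H(x)$ does not depend on $(p_i,q_i)$. A non-zero $F\in\wedge^2H(x)$ defines a non-zero holomorphic function $F(p_i,q_i)$ of these two variables.
\item[(b)] If $F\in\wedge^2H(0)$ has rank $2$, then $\partial_{y_j}A(F)\neq 0$ for some $j$. This follows from Lemma \ref{deriv} (i), since $\psi(s\wedge s')=s^2\,d(s'/s)\neq 0$.
\end{enumerate}

\subsection{Halving the rank}
By a \emph{face} we mean a subspace $Q\subset P$ defined by the vanishing of some of the coordinates $u,t_1,\ldots,t_n$. We denote by $J(Q)$ the set of indices $i$ for which $t_i$ is not set equal to zero. For $x\in Q$, a tensor $F\in\wedge^2H(x)$ is \emph{$Q$-critical} if
$$\partial_{y_j}A(F)=0\ \mbox{ for all } j,\qquad \partial_{t_i}A(F)=0\ \mbox{ for all } i\in J(Q).$$
Let $\Cr_k(Q)\subset Q$ be the set of points carrying a non-zero $Q$-critical tensor of rank at most $2k$. It is the image of a closed analytic subset of $Q\times\PP(\wedge^2\CC^M)$, so it is closed and analytic. By (b),
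\begin{equation}\label{ranktwo}
0\notin\Cr_1(Q)\ \mbox{ for every face } Q.
\end{equation}

We write $\phi_k(R)$ for the dimension of the cone of tensors of rank at most $2k$ in $\wedge^2\CC^R$. Such a tensor is a sum of two tensors of rank at most $2\lceil k/2\rceil$. Hence
\begin{equation}\label{half}
\phi_k(R)\leq 2\,\phi_{\lceil k/2\rceil}(R).
\end{equation}
For an irreducible analytic germ $W$ at $0\in P$, let $R(W)$ be the dimension of $H(x)$ at a general point of $W$. The next two lemmas compare $R(W)$ with the existence of critical tensors, in opposite directions.

\begin{lemma}\label{exist}
Let $W\subset Q$ be an irreducible germ at $0$ of codimension at most $c$. If $\phi_k(R(W))>c$, then $W\subset\Cr_k(Q)$.
\end{lemma}

\begin{proof}
Let $x\in W$ be general. By Lemma \ref{deriv} (iii), the linear map $\wedge^2H(x)\rightarrow T_x^\vee Q$ given by the derivative of $A$ takes values in the conormal space of $W$. Its kernel has codimension at most $c$ and consists of $Q$-critical tensors. It therefore meets the cone of tensors of rank at most $2k$ outside the origin.
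\end{proof}

\begin{lemma}\label{grow}
Let $W\subset\Cr_k(Q)$ be an irreducible germ at $0$ of codimension at most $c$ in $Q$. For $I\subset J(Q)$, set $Q':=Q\cap\{t_i=0: i\in I\}$, and let $W'$ be a component of the germ $W\cap Q'$. Then $W'$ has codimension at most $c$ in $Q'$, and
$$\phi_k(R(W'))\geq |I|-c+1.$$
\end{lemma}

\begin{proof}
The first assertion holds because $Q'$ is cut out by $|I|$ coordinates. Choose a general point $x\in W'$. Let $\Pi\subset Q'$ be the polydisc through $x$ on which only the $2|I|$ coordinates $(p_i,q_i)_{i\in I}$ vary. Then
$$\dim(W'\cap\Pi)\geq 2|I|-c.$$
By (a), the space $H:=H(x)$ is constant along $\Pi$. By Lemma \ref{deriv} (ii), the set $W'\cap\Pi$ lies in the projection of the incidence variety
$$\bigl\{([F],(p_i,q_i)_{i\in I})\in\PP(\wedge^2H)\times\Pi:\ \mathrm{rk}\,F\leq 2k,\ \ F(p_i,q_i)=0\mbox{ for } i\in I\bigr\}.$$
Again by (a), the fibre of this variety over any $[F]$ has dimension at most $|I|$. Thus $2|I|-c\leq \phi_k(R(W'))-1+|I|$.
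\end{proof}

\begin{proposition}\label{local}
Let $Q$ be a face and $c\geq 1$. If $\Cr_k(Q)$ contains an irreducible germ at $0$ of codimension at most $c$ in $Q$, then
$$|J(Q)|<3c\,\lceil\log_2k\rceil.$$
\end{proposition}

\begin{proof}
Suppose not. If $k\geq 2$, apply Lemma \ref{grow} with $|I|=3c$. It gives a germ $W'$ of codimension at most $c$ in $Q'$, with $\phi_k(R(W'))\geq 2c+1$. By (\ref{half}) we have $\phi_{\lceil k/2\rceil}(R(W'))>c$. Lemma \ref{exist} then gives
$$W'\subset\Cr_{\lceil k/2\rceil}(Q').$$
So the hypothesis holds for $Q'$ and $\lceil k/2\rceil$, with the same $c$, and $|J(Q')|=|J(Q)|-3c$. After $\lceil\log_2k\rceil$ such steps we reach a face $Q''$ with $0\in\Cr_1(Q'')$. This contradicts (\ref{ranktwo}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{petri}]
A general spin curve has $h^0(C,\eta)\leq 1$, so $c\geq 1$. Let $Z^\circ\subset Z$ be a dense open subset on which the hypothesis holds. Proposition \ref{nsnodes} provides a family with $n\geq\frac{g-1}{2}-3c$, from which we construct $P$.

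Universal deformation spaces are smooth, so the preimage of $Z^\circ$ in $P^\circ$ has codimension at most $c$ at every point of $\Gamma-\{0\}$. On a smooth curve every first order deformation is obtained by regluing a disc. Lemma \ref{deriv} (i) shows that tensors in the kernel of the Gaussian map are $P$-critical, and so this preimage lies in $\Cr_k(P)$. By semicontinuity of dimension, $\Cr_k(P)$ has codimension at most $c$ at $0$. Proposition \ref{local} gives
$$\tfrac{g-1}{2}-3c\leq n<3c\,\lceil\log_2k\rceil,$$
that is, $g\leq 6c\lceil\log_2(2k)\rceil$.

For the last assertion, let $Z$ be a component of the closure of the locus where $\psi_\eta$ is not injective. By Clifford's theorem we may take $2k\leq (g+1)/2$, and then $\lceil\log_2(2k)\rceil\leq\log_2g$.
\end{proof}

The lower bound on the codimension of $\cS_g^r$ stated after Theorem \ref{petri} follows from (\ref{rank}).

\section{Dimension and irreducibility of the loci $\cS_g^r$}

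We fix $r\geq 2$ and set
$$c_r:=\binom{r+1}{2},\qquad L:=\lceil\log_2(r+2)\rceil,\qquad g_0:=6(c_r+1)L+1.$$

\begin{proposition}\label{dim}
For $g\geq g_0$, the locus $\cS_g^r$ is non-empty, normal and Cohen-Macaulay, of pure codimension $c_r$. At a general point of each component, $h^0(C,\eta)=r+1$ and $\psi_\eta$ is injective.
\end{proposition}

\begin{proof}
The locus contains hyperelliptic spin curves. Let $Z\subset\cS_g^r$ be any irreducible subvariety of codimension at most $c_r+1$ in $\cS_g$, and let $[C,\eta]\in Z$ be general. By Theorem \ref{petri}, the kernel of $\psi_\eta$ contains no non-zero tensor of rank at most $r+2$. If $H^0(C,\eta)$ contained a subspace of dimension $r+2$, then $\psi_\eta$ would have rank at least $\binom{r+2}{2}>c_r+1$, contradicting (\ref{rank}). Thus $h^0(C,\eta)=r+1$ and $\psi_\eta$ is injective. At such a point $A$ is a submersion, so $\cS_g^r$ is smooth of codimension $c_r$.

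By Harris' bound, this applies to every component of $\cS_g^r$ and to every divisor in a component. Hence $\cS_g^r$ has pure codimension $c_r$ and is regular in codimension one. As a pull-back of the Pfaffian variety having the expected codimension, it is Cohen-Macaulay. It is normal by Serre's criterion.
\end{proof}

Next we show that every component comes from genus $g_0$.

\begin{proposition}\label{descend}
Let $g\geq g_0$ and let $Z$ be a component of $\cS_g^r$. There exists $[C,\eta]\in\cS_{g_0}$, with $h^0(C,\eta)=r+1$ and $\psi_\eta$ injective, such that the closure $\overline{Z}\subset\sbar_g$ contains every NS curve obtained by identifying $g-g_0$ pairs of points on $C$.
\end{proposition}

\begin{proof}
For $g=g_0$ this is Proposition \ref{dim}, so let $g>g_0$. Apply Proposition \ref{nsnodes} to the set $Z^\circ$ of points of $Z$ lying on no other component, and construct $P$, with $n\geq\frac{g-1}{2}-3c_r$. Let $W$ be a component of the germ $\{x\in P:\dim H(x)\geq r+1\}$ which contains $\Gamma$. It has codimension at most $c_r$, and $W\cap P^\circ$ maps to $Z$. Let $W_1$ be a component of $W\cap\{t_1=0\}$.

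We claim that none of the coordinates $u,t_2,\ldots,t_n$ vanishes identically on $W_1$. Otherwise $W_1$ has codimension at most $c_r-1$ in a face $Q$ with $|J(Q)|\geq n-2$. For $k:=\lfloor (r+1)/2\rfloor$ we have $\phi_k(R(W_1))\geq c_r$, so $W_1\subset\Cr_k(Q)$ by Lemma \ref{exist}. Proposition \ref{local} gives $n-2<3c_r(L-1)$. Thus $g<6c_rL+5$, which contradicts $g>g_0$.

A general point of $W_1$ therefore gives a point of $\overline{Z}\cap B_0^\circ$. This intersection has pure dimension $\dim Z-1=3g-4-c_r$, and it consists of curves whose normalization lies in $\cS_{g-1}^r$. By Proposition \ref{dim}, the curves in $B_0^\circ$ whose normalization lies in a given component of $\cS_{g-1}^r$ form an irreducible family of the same dimension $3g-4-c_r$. Hence there is a component $Z'$ of $\cS_{g-1}^r$ such that $\overline{Z}$ contains every curve obtained by identifying two points on a member of $Z'$.

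We apply the induction hypothesis to $Z'$ and obtain $[C,\eta]$. A curve obtained by identifying $g-1-g_0$ pairs of points on $C$ is a limit of members of $Z'$. Any further pair of smooth points extends to a pair of sections of the smoothing, and identifying these sections gives a family in $\overline{Z}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bn}]
Since $r\geq 2$, the hypothesis implies
\begin{equation}\label{range}
g\geq 6(r^2+r+2)L+(r+2)^2=2g_0+(r+2)^2-2.
\end{equation}
By Proposition \ref{dim}, only irreducibility remains to be proved.

Let $\cT\subset\sbar_g$ be the closed set of stable spin curves with $h^0\geq r+1$ and $h^0\equiv r+1\bmod 2$. The closure of a component of $\cS_g^r$ is a component of $\cT$. We call an NS curve in $\cT$ \emph{regular} if the matrix $A$ of its universal deformation is a submersion at the origin. Since Pfaffian varieties are normal, a regular curve lies on a single component of $\cT$.

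Let $Z_1,Z_2$ be components of $\cS_g^r$, and let $[C_1,\eta_1],[C_2,\eta_2]\in\cS_{g_0}$ be the spin curves given by Proposition \ref{descend}. Let $[E,\eta_E]$ be an elliptic spin curve with $h^0(E,\eta_E)\equiv r+1\bmod 2$. We form an NS curve $X$ of genus $g$ by joining $E$ to each of $C_1,C_2$ at $r+1$ general points, and joining $C_1$ to $C_2$ at
$$g-2g_0-2r-1\geq (r+1)^2$$
general points; the inequality is (\ref{range}). Then $X\in\cT$.

The curve $X$ is regular. Indeed, write $H_1,H_2,H_E$ for the spaces of sections on its three components, and suppose that $F\in\wedge^2(H_1\oplus H_2\oplus H_E)$ is annihilated by all derivatives of $A$. By Lemma \ref{deriv} (i) and the injectivity of $\psi_{\eta_1}$ and $\psi_{\eta_2}$, the components of $F$ in $\wedge^2H_1$ and $\wedge^2H_2$ vanish. Also $\wedge^2H_E=0$. By Lemma \ref{deriv} (ii), the component in $H_1\otimes H_2$ vanishes at $(r+1)^2$ general points of $C_1\times C_2$, so it is zero. The same argument applies to $H_1\otimes H_E$ and $H_2\otimes H_E$. Thus $F=0$.

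We now show that $X\in\overline{Z}_1$. The subcurve $C_2\cup E$ is a connected even stable spin curve, of some genus $h$. Consider all NS curves obtained by joining $C_1$ to a smooth even spin curve of genus $h$, at as many points as in $X$. Since $\cS_h^+$ is irreducible, their closure is an irreducible subset $\mathcal{V}\subset\cT$, and it contains $X$. A rational curve with $h$ NS nodes is also an even stable spin curve. Hence $\mathcal{V}$ contains an NS curve $X'$ with normalization $C_1\sqcup\PP^1$.

The curve $X'$ is regular, because its space of sections is $H_1$ and $\psi_{\eta_1}$ is injective. Smoothing one node between $C_1$ and $\PP^1$ turns $X'$ into an irreducible NS curve with normalization $C_1$. So $X'\in\overline{Z}_1$ by Proposition \ref{descend}. As $\overline{Z}_1$ is the only component of $\cT$ through $X'$, we have $\mathcal{V}\subset\overline{Z}_1$, and therefore $X\in\overline{Z}_1$.

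By symmetry $X\in\overline{Z}_2$. Since $X$ is regular, $Z_1=Z_2$.
\end{proof}

\end{document}
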